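\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[english]{babel}
\usepackage{enumerate}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bG}{\overline{\Gamma}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Generic Continuity and Differentiable Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
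\noindent
We prove that every topological manifold of dimension other than four has an atlas whose
transition maps are differentiable at every point, and that this atlas is unique up to isomorphism.
In dimension four we use the generic continuity of derivatives to show that both existence and
uniqueness fail. In all dimensions, the transition maps of a differentiable manifold can be chosen
locally bi-Lipschitz and polynomial time computable, with Taylor expansions of all orders at every point.
\end{abstract}

\maketitle

\section{Introduction}

A derivative need not be continuous, but by a theorem of Baire it is continuous at all
sufficiently generic points. The possible sets of discontinuities are the meager $F_\sigma$ sets,
see Bruckner and Leonard~\cite{BL}. Kuyper and Terwijn~\cite{KT} found the effective content of
this fact: the 1-generic reals are the common points of continuity of the derivatives of
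differentiable computable functions, and also of the polynomial time computable ones.
These results measure the gap between differentiability and continuous differentiability for
functions. Here we study the same gap for manifolds.
Whitney~\cite{Whitney} showed that every $C^1$ manifold has an essentially unique compatible
$C^\infty$ structure. Hence the examples of Kervaire~\cite{Kervaire} and Milnor~\cite{Milnor}
show that a topological manifold may have no $C^1$ structure, or several.
We ask what remains of these phenomena when the derivatives are only required to exist.

Call an atlas \emph{differentiable} if all its transition maps are (Fr\'echet) differentiable at
every point. A \emph{differentiable manifold} is a manifold with such an atlas, and a homeomorphism
between two of them is \emph{bidifferentiable} if it and its inverse are differentiable at every point.

\begin{thm}\label{thm-main}
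\leavevmode
\begin{enumerate}[\rm (i)]
\item Let $n\neq4$. Every topological $n$-manifold has a differentiable atlas, and every
homeomorphism between differentiable $n$-manifolds can be approximated by bidifferentiable homeomorphisms.
\item There are closed topological $4$-manifolds with no differentiable atlas. There are also
homeomorphic closed smooth $4$-manifolds between which no homeomorphism is bidifferentiable.
\end{enumerate}
\end{thm}

Part (ii) is Theorem~\ref{thm-four} below, and part (i) is Theorem~\ref{thm-notfour}.
For example, Kervaire's manifold is differentiable in the literal sense of the word, and every
exotic $7$-sphere is bidifferentiably homeomorphic to the standard one. On the other hand,
Freedman's $E_8$ manifold~\cite{Freedman} is not differentiable.

So Whitney's theorem is false for differentiable manifolds. In sections~\ref{sec-higher}
and~\ref{sec-poly} we prove the following effective substitute, which also holds in dimension four.

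\begin{thm}\label{thm-regular}
Every maximal differentiable atlas contains an atlas whose transition maps are locally bi-Lipschitz,
are locally polynomial time computable, have Taylor expansions of all orders at every point, and are
$C^\infty$ outside a closed null set. This atlas is unique up to a homeomorphism which, together
with its inverse, has the same properties.
\end{thm}

We have not found differentiable atlases treated in the literature. The closest earlier work
concerns Lipschitz atlases. Sullivan~\cite{Sullivan} proved that these exist and are unique for
$n\neq4$ (see also Tukia and V\"ais\"al\"a~\cite{TV}), and Donaldson and Sullivan~\cite{DS} proved
that this fails for $n=4$. For conditions under which a Lipschitz manifold is smoothable, see
Heinonen and Keith~\cite{HK} and Gao~\cite{Gao}. A Lipschitz map need only be differentiable almost
everywhere, and a differentiable map need not be locally Lipschitz, so neither class contains the
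other. Theorems~\ref{thm-main} and~\ref{thm-regular} together strengthen Sullivan's existence theorem.

Our proofs follow the scheme of Edwards and Kirby~\cite{EK} and Sullivan~\cite{Sullivan}, in which
everything rests on cutting off an embedding that is close to the identity. We add two ingredients.
The first is a Baire category argument, which shows that \emph{every} class of maps admitting such
cut-offs approximates all bidifferentiable maps. Combined with~\cite{DS} this gives part~(ii) of
Theorem~\ref{thm-main}. The second is a self-similar cut-off that preserves differentiability,
the Lipschitz condition and polynomial time computability. It does not use the almost
parallelizable hyperbolic manifolds on which Sullivan's proof depends.

Throughout, $n\geq2$, and manifolds are Hausdorff, second countable and without boundary.
\emph{Smooth} means $C^\infty$. We write $|w|$ for the maximum norm, which is $0$ on $\R^0$,
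and $N(A,r)$ for the open $r$-neighborhood of $A$. An \emph{embedding} is a continuous injection
from an open subset of an $n$-manifold into an $n$-manifold; by invariance of domain its image is open.
For a map $f$ between subsets of $\R^n$ we call
\[\Delta(f)=\sup_w|f(w)-w|\]
its \emph{displacement}. A \emph{tolerance} on a manifold $M$ is a continuous function
$\eps:M\to(0,\infty)$. Two maps into a metric space are \emph{$\eps$-close} if their values at $p$
are less than $\eps(p)$ apart wherever both are defined. A map \emph{can be approximated} by maps
of some kind if for every tolerance $\eps$ there is an $\eps$-close map of that kind with the same domain.

\section{Flexible pseudogroups}

A \emph{pseudogroup} is a class $\Gamma$ of embeddings in $\R^n$ that contains the identity,
is closed under composition, inversion and restriction to open sets, and contains every embedding
that locally belongs to it. A \emph{$\Gamma$-atlas} is an atlas with transition maps in $\Gamma$.
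The notions of $\Gamma$-manifold, $\Gamma$-embedding and $\Gamma$-homeomorphism are defined through
charts, as usual. We write $\cD$ for the pseudogroup of all $f$ such that $f$ and $f^{-1}$ are
everywhere differentiable, and $\cL$ for that of all $f$ such that $f$ and $f^{-1}$ are locally Lipschitz.

We will use the next two facts many times, mostly without mention. Let $\Delta(f)\leq\delta$.
First, if $f$ is continuous on the closed cube of radius $\delta$ about $w$, then $w$ is in the
image of $f$, by Brouwer's fixed point theorem. Second, if $f$ is injective on all sets of
diameter at most $2\delta$, then $f$ is injective. Thus embeddings of sufficiently small
displacement that agree on overlaps of a fixed width patch together to an embedding.
On manifolds these facts take the following standard form.

\begin{lem}\label{lem-close}
Let $h:M\to M'$ be a homeomorphism.
\begin{enumerate}[\rm (i)]
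\item If embeddings $g_i:W\to M'$ converge to $h|_W$ locally uniformly and $C\subseteq h(W)$ is
compact, then $C\subseteq g_i(W)$ for large $i$, and $g_i^{-1}\to h^{-1}$ uniformly on~$C$.
\item For every open cover of $M$ there is a tolerance $\eps$ such that a partial map that is
$\eps$-close to $h$, and injective on each member of the cover, is injective.
\item There is a tolerance $\eps$ such that every embedding of $M$ that is $\eps$-close to $h$ is onto.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume $h=\id$. Part (i) follows from the first fact above, applied in finitely many charts.
Part (iii) follows from (i), using a locally finite cover by compact sets. For (ii), let
$\lambda(p)$ be the supremum of the $r\leq1$ such that the $r$-ball about $p$ lies in a member of
the cover, and take $\eps=\lambda/4$. Two points $p,q$ with the same image are then less than
$\max(\lambda(p),\lambda(q))/2$ apart, so they lie in a common member.
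\end{proof}

\begin{defi}\label{def-flexible}
A pseudogroup $\Gamma$ is \emph{flexible} if it satisfies the following conditions.
\begin{enumerate}
\item[(F1)] It contains every embedding with nowhere vanishing Jacobian that is given by
polynomials with rational coefficients.
\item[(F2)] Let $0\leq k\leq n$, and write points as $(x,y)\in\R^k\times\R^{n-k}$. For all $a>1$
and $\eps>0$ there is $\delta>0$ as follows. If $f\in\Gamma$ has domain $\{|y|<2\}$, is the identity
for $|x|\geq1$, and has $\Delta(f)\leq\delta$, then there is a homeomorphism $F\in\Gamma$ of $\R^n$
with $\Delta(F)\leq\eps$ that equals $f$ on $\{|y|\leq1\}$ and is the identity outside
$\{|x|\leq a,\ |y|\leq2\}$.
\end{enumerate}
\end{defi}

The handle induction of~\cite{EK} turns (F2) into a cut-off near an arbitrary compact set.
We give the proof, because we need a bound that depends on neither the set nor the scale.

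\begin{prop}\label{prop-cutoff}
Let $\Gamma$ be flexible. For every $\eps>0$ there is $\delta>0$ as follows. Let $A\subseteq\R^n$
be compact, let $r>0$, and let $f\in\Gamma$ have domain $N(A,r)$ and $\Delta(f)\leq\delta r$.
Then there is a homeomorphism $F\in\Gamma$ of $\R^n$ with $\Delta(F)\leq\eps r$ that equals $f$
on $A$ and is the identity outside $N(A,r)$.
\end{prop}
\begin{proof}
After a rational rescaling we have $3\leq r\leq4$. Let $X$ be the union of the closed cubes of the
integer grid that meet $A$, and let $X^k$ be its $k$-skeleton. Then $f$ is defined on $N(X,2)$.
Put $s_{-1}=\frac14$ and $s_k=s_{k-1}/8$. We construct homeomorphisms $F_k\in\Gamma$ of $\R^n$
that equal $f$ on $N(X^k,s_k)$ and are the identity outside $N(X,1)$, such that $\Delta(F_k)$ tends
to $0$ with $\delta$, uniformly in $A$ and $f$. We start with $F_{-1}=\id$, and in the end we take $F=F_n$.

Given $F_{k-1}$, let $s=s_{k-1}$ and $g=F_{k-1}^{-1}f$. Then $g$ is the identity on $N(X^{k-1},s)$.
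For a $k$-face $Q$ of $X$, translate and permute the coordinates so that
$Q=\{|x|\leq\frac12,\ y=0\}$. On $\{|y|<s/4\}$, let $g_Q$ be $g$ for $|x|\leq\frac12$ and the identity
for $|x|\geq\frac12-s$. These definitions agree on the overlap, so $g_Q\in\Gamma$ if $\Delta(g)<s/2$.
Rescale $x$ and $y$ and apply (F2). We obtain a homeomorphism $G_Q\in\Gamma$ of small displacement
that equals $g_Q$ on $\{|y|\leq s_k\}$ and is the identity outside
\[B_Q=\big\{|x|\leq\tfrac12-\tfrac s2,\ |y|\leq\tfrac s4\big\}.\]
In the original coordinates, a point of $B_Q$ has $k$ coordinates at distance at least $s/2$ from $\Z$,
and the others at distance at most $s/4$. So the boxes $B_Q$ are pairwise disjoint and miss
$N(X^{k-1},s/2)$. Let $G$ be the composition of all the $G_Q$.

A point of $N(X^k,s_k)$ lies either in $N(X^{k-1},s/2)$, where $G=\id=g$, or in some
$B_Q\cap\{|y|<s_k\}$, where $G=G_Q=g$. Hence $F_k=F_{k-1}G$ equals $f$ on $N(X^k,s_k)$.
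Finally $\Delta(G)=\max_Q\Delta(G_Q)$, and the instance of (F2) that we used depends only on $k$.
This gives the uniformity.
\end{proof}

\section{Limits of embeddings}

In this section $\Gamma$ is a flexible pseudogroup. Let $\bG$ be the class of embeddings $f$ such
that every point of the domain has a neighborhood on which $f$ is a uniform limit of members
of $\Gamma$. By Lemma~\ref{lem-close}(i), $\bG$ is again a pseudogroup. We will see that $\Gamma$
and $\bG$ give rise to the same manifolds. The first step is to patch local approximations,
as in~\cite{Sullivan}.

\begin{prop}\label{prop-approx}
Every $\bG$-homeomorphism $h:M\to M'$ between $\Gamma$-manifolds can be approximated by
$\Gamma$-homeomorphisms.
\end{prop}
\begin{proof}
Cover $M$ by open sets, each relatively compact in a chart, on which $h$ is a uniform limit of
$\Gamma$-embeddings. By Ostrand's theorem~\cite[Section 3.2]{Engelking}, we may assume after
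refining that the cover is locally finite and is the union of $n+1$ families of pairwise disjoint
sets. Choose a compact subset of each member in such a way that these compact sets still cover $M$.

Call a closed set $A$ \emph{good} if it has an open neighborhood $O$ such that for every tolerance
$\eps$ on $M$ some $\Gamma$-embedding $O\to M'$ is $\eps$-close to $h$. Let $(W_j)$ be one of the
$n+1$ families, with compact sets $B_j\subseteq W_j$. We show that if $A$ is good then so is
$A\cup\bigcup_jB_j$. It follows that $M$ is good, and Lemma~\ref{lem-close}(iii) finishes the proof.

Choose open sets $V\supseteq A$ and $V_j\supseteq B_j$ with $\overline V\subseteq O$ and
$\overline{V_j}\subseteq W_j$. Let $C_j\subseteq O\cap W_j$ be a compact neighborhood of
$\overline V\cap\overline{V_j}$. Working in the chart containing $W_j$, choose $r_j$ such that
$N(C_j,r_j)$ has compact closure in $O\cap W_j$.

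Take $\Gamma$-embeddings $g:O\to M'$ and $g_j:W_j\to M'$ close to $h$. By Lemma~\ref{lem-close}(i),
$g_j^{-1}g$ is defined on $N(C_j,r_j)$ and is close to the identity there.
Proposition~\ref{prop-cutoff} gives a $\Gamma$-homeomorphism $F_j$ of $W_j$, close to the identity,
with $g_jF_j=g$ on $C_j$. Define $\tilde g$ to be $g$ on $V$ and $g_jF_j$ on $V_j$. This map is well
defined and is locally a $\Gamma$-embedding. Since the family $(W_j)$ is locally finite, we can choose
$g$ and the $g_j$ so that $\tilde g$ is within any given tolerance of $h$.

It remains to check injectivity. A point of $\overline V\cap\overline{V_j}$ has the neighborhood
$C_j$, on which $\tilde g$ agrees with $g$. Every other point has a neighborhood that meets at most one of
the sets $V$ and $V_j$. So $\tilde g$ is injective on each member of an open cover of $M$ that does not
depend on $g$ and the $g_j$, and Lemma~\ref{lem-close}(ii) applies.
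\end{proof}

The next lemma removes an arbitrary closed set of possible exceptions.
It is essential that $\eta$ does not depend on this set.

\begin{lem}\label{lem-remove}
There is $\eta\in(0,\frac1{10}]$, depending only on $\Gamma$, with the following property. Let
$K\subseteq\R^n$ be closed and nonempty, and let $f:U\to\R^n$ be an embedding such that
$f|_{U\setminus K}\in\bG$ and
\[|f(w)-w|\leq\eta\dist(w,K)\qquad\text{for all }w\in U.\]
Then $f\in\bG$.
\end{lem}
\begin{proof}
Take $\delta$ from Proposition~\ref{prop-cutoff} for $\eps=\frac14$, and let
$\eta=\min(\delta/6,\frac1{10})$. Write $d(w)=\dist(w,K)$. Let $W$ be an open cube with
$\overline W\subseteq U$, and let $r>0$ be so small that $N(\overline W,r)\subseteq U$.
We find a $\Gamma$-embedding of $W$ that is within $r$ of $f$.

By Proposition~\ref{prop-approx} there is a $\Gamma$-embedding $g$ of $U\setminus K$ with
$|g-f|\leq\eta r$. Let
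\[A=\{w\in\overline W:2r\leq d(w)\leq4r\}.\]
On $N(A,r)$ we have $r<d<5r$, so $g$ is defined there and has displacement at most
$6\eta r\leq\delta r$. Hence there is a homeomorphism $F\in\Gamma$ of $\R^n$ with $F=g$ on $A$ and
$\Delta(F)\leq r/4$. On $W$, let $\tilde g$ be $F$ where $d\leq4r$ and $g$ where $d\geq2r$.
Then $\tilde g$ is locally in $\Gamma$, and $|\tilde g-f|\leq r/4+4\eta r<r$.

Suppose that $\tilde g(v)=\tilde g(w)$ with $v\neq w$. As $F$ and $g$ are injective, we may assume
that $d(v)<2r$ and $d(w)>4r$. But then
\[\tfrac12d(w)<d(w)-d(v)\leq|v-w|\leq\tfrac r4+\eta r+\eta\, d(w)<\tfrac12d(w),\]
which is absurd. So $\tilde g\in\Gamma$.
\end{proof}

\begin{prop}\label{prop-atlas}
Every $\bG$-manifold has a $\Gamma$-atlas that is $\bG$-compatible with the given atlas.
\end{prop}
\begin{proof}
Let $\phi_j:U_j\to\R^n$, $j=1,2,\dots$, be charts with bounded images that cover the manifold.
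We define charts $\psi_j$ on $U_j$ that are $\bG$-compatible with the given atlas and
$\Gamma$-compatible with each other.

Suppose that $\psi_i$ is defined for $i<j$. These charts make $O=U_j\cap\bigcup_{i<j}U_i$ into a
$\Gamma$-manifold, and $\phi_j:O\to\phi_j(O)$ is a $\bG$-homeomorphism. Let
$K=\R^n\setminus\phi_j(O)$. By Proposition~\ref{prop-approx} there is a $\Gamma$-homeomorphism
$g:O\to\phi_j(O)$ with $|g(p)-\phi_j(p)|<\eta\dist(\phi_j(p),K)$ for all $p\in O$. Let $\psi_j$ be
$g$ on $O$ and $\phi_j$ on $U_j\setminus O$. Then $\psi_j\phi_j^{-1}$ is a continuous bijection of
$\phi_j(U_j)$, and it belongs to $\bG$ by Lemma~\ref{lem-remove}. So $\psi_j$ is as required.
\end{proof}

\section{Approximation of differentiable maps}

By Baire's theorem, the restriction of a derivative to any nonempty closed set has a point of
continuity. We apply a uniform version of the category argument behind this theorem to the set where
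approximation fails.

\begin{thm}\label{thm-baire}
If $\Gamma$ is flexible, then $\cD\subseteq\bG$.
\end{thm}
\begin{proof}
Let $h\in\cD$ have domain $U$, and let $K$ be the set of points of $U$ that have no neighborhood on
which $h$ belongs to $\bG$. Then $K$ is closed in $U$, and $h|_{U\setminus K}\in\bG$.
Assume that $K\neq\emptyset$.

Let $\eps=\eta/4$, with $\eta$ as in Lemma~\ref{lem-remove}. For an invertible rational matrix $A$ and
an integer $m\geq1$, let $K_{A,m}$ be the set of $v\in K$ such that $N(v,1/m)\subseteq U$ and
\begin{equation}\label{eq-uniform}
|Ah(w)-Ah(v)-(w-v)|\leq\eps|w-v|\qquad\text{for all }w\in N(v,1/m).
\end{equation}
These sets are closed in $K$ because $h$ is continuous. They cover $K$ because $h$ has an invertible
derivative at every point. Since $K$ is locally compact, one of them has nonempty interior in $K$.
So there are $A$, $m$, and a closed cube $Q\subseteq U$ of diameter less than $1/m$, centered at a
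point $p\in K$, such that $K_0=K\cap Q$ is contained in $K_{A,m}$. As $A\in\Gamma$, we may replace $h$
by $Ah$ and assume that $A$ is the identity.

By \eqref{eq-uniform}, the map $h-\id$ is $\eps$-Lipschitz on $K_0$. Extend its restriction to $K_0$,
one coordinate at a time, to an $\eps$-Lipschitz map $u:\R^n\to\R^n$. Then $g=\id+u$ is a homeomorphism
of $\R^n$ whose inverse is $2$-Lipschitz. Moreover $g\in\bG$. Indeed, on any cube we can mollify $u$
and approximate the result in $C^1$ by a rational polynomial map $q$. Then $q$ is $\frac12$-Lipschitz
on the cube, so $\id+q\in\Gamma$ there by (F1).

Let $w\in Q$, and let $v$ be a nearest point of $K_0$. Since $u(v)=h(v)-v$, we have
\[|h(w)-g(w)|\leq|h(w)-h(v)-(w-v)|+|u(w)-u(v)|\leq2\eps\dist(w,K_0).\]
So $f=g^{-1}h$ satisfies $|f(w)-w|\leq\eta\dist(w,K_0)$ on $Q$. Also, $f$ belongs to $\bG$ on
$\mathrm{Int}(Q)\setminus K_0$. By Lemma~\ref{lem-remove} it belongs to $\bG$ on $\mathrm{Int}(Q)$,
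and hence so does $h=gf$. This contradicts $p\in K$.
\end{proof}

\begin{cor}\label{cor-baire}
Let $\Gamma$ be flexible. Every differentiable manifold has a $\Gamma$-atlas that is $\bG$-compatible
with its given atlas. If two manifolds have atlases that are both differentiable and $\Gamma$-atlases,
then every bidifferentiable homeomorphism between them can be approximated by $\Gamma$-homeomorphisms.
\end{cor}
\begin{proof}
Combine Theorem~\ref{thm-baire} with Propositions~\ref{prop-atlas} and~\ref{prop-approx}.
\end{proof}

This allows us to bring in gauge theory. The following theorem was proved for quasiconformal maps,
which locally include the bi-Lipschitz ones.

\begin{thm}{\rm (Donaldson and Sullivan \cite{DS})}\label{thm-DS}
There are closed topological $4$-manifolds, such as the $E_8$ manifold, that have no $\cL$-atlas.
There are closed smooth $4$-manifolds that are homeomorphic but not $\cL$-homeomorphic.
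\end{thm}

\begin{thm}\label{thm-four}
The manifolds in the first statement of Theorem~\ref{thm-DS} have no differentiable atlas.
Between those in the second statement there is no bidifferentiable homeomorphism.
\end{thm}
\begin{proof}
The pseudogroup $\cL$ is flexible. This is due to Sullivan~\cite{Sullivan}, and it is also part of
Theorem~\ref{thm-flexible} below. Now apply Corollary~\ref{cor-baire} with $\Gamma=\cL$.
\end{proof}

We do not know whether every differentiable $4$-manifold is smoothable, nor whether every Lipschitz
$4$-manifold has a differentiable atlas.

\section{Cutting off differentiable maps}\label{sec-cons}

We now turn to the positive half of Theorem~\ref{thm-main}, for which we need the following result.

\begin{thm}\label{thm-flexible}
The pseudogroups $\cD$, $\cL$ and $\cD\cap\cL$ are flexible.
\end{thm}

In this section $\Gamma$ is one of these three pseudogroups. All auxiliary smooth maps and all
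neighborhoods below are chosen before the map that is to be modified. We call a map \emph{small} if
its displacement tends to $0$ with $\delta$, uniformly in the given map, and we always assume that
$\delta$ is sufficiently small. By a \emph{coordinatewise change} we mean conjugation by a product of
smooth bi-Lipschitz diffeomorphisms of $\R$. Such changes preserve smallness.

We first show how to fill a hole. The proof is the infinite repetition argument of Mazur and Morse,
in the form used by Gehring~\cite{Gehring}. We perform the repetition inside a thin cusp, in order to
obtain a derivative at its tip.

\begin{lem}\label{lem-fill}
Let $0<r<r'$ be rational. For every $\eps>0$ there is $\delta>0$ as follows. If $g\in\Gamma$ has domain
$\{r<|w|<r'\}$ and $\Delta(g)\leq\delta$, then there is $G\in\Gamma$ with domain $\{|w|<r'\}$ and
$\Delta(G)\leq\eps$ that equals $g$ for $|w|>(r+r')/2$.
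\end{lem}
\begin{proof}
Write $w=(t,z)\in\R\times\R^{n-1}$.

\textit{Construction.}
Fix a smooth function $b$ with $b'>0$ such that $b(t)=t$ for $t\leq20$ and $b(t)=30-1/\log t$ for
$t\geq21$. Let
\[\kappa(t,z)=(b(t),b'(t)z),\qquad Z=\{t>-21,\ |z|<21\}.\]
On $Z$, the map $\kappa$ is a smooth Lipschitz embedding onto a bounded cusp with tip $q=(30,0)$.
Fix an integer $R$ such that the closure of $\kappa(Z)$ lies in $\{|w|<R-2\}$. After a coordinatewise
change, we may assume that $g$ has domain $\{1<|w|<R\}$ and that $G$ is to equal $g$ for $|w|>R-1$.

Let $v=(0,10,0,\dots,0)$. Fix a smooth diffeomorphism $\phi$ of $\R^n$ that is the translation by $v$
for $|w|\leq4$ and the identity for $|w|\geq19$. Put
\[\psi=\phi g\phi^{-1},\qquad c=\psi g^{-1}.\]
The map $\psi$ is defined at all $w$ with $|w|<R$ and $|w-v|>1$. The map $c$ is the identity for
$20\leq|w|<R-1$. Extending it by the identity, we regard $c$ as a small embedding of the complement of
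the closed cubes of radius $2$ about $0$ and $v$.

Let $\tau(t,z)=(t+50,z)$ and $\Pi=\{\tau^i(0),\tau^i(v):i\geq0\}$. Let $c_1$ be $\tau^ic\tau^{-i}$ on
$N(\tau^i(0),25)$ for $i\geq0$, and the identity outside these cubes. So $c_1$ is defined off the
closed cubes of radius $2$ about the points of $\Pi$. Next let
\[\sigma(t,z)=(t+50\chi(z_1),z),\qquad c_2=\sigma c_1\sigma^{-1},\]
where $\chi:\R\to[0,1]$ is smooth, equal to $1$ on $(-\infty,4]$ and to $0$ on $[6,\infty)$.
Thus $\sigma=\tau$ on the cubes $N(\tau^i(0),4)$, and $\sigma=\id$ on the cubes $N(\tau^i(v),4)$.
It follows that $c_2$ has the same holes as $c_1$, except the one at $0$. It also follows that
$c_2=c_1$ on $\{2<|w-p|<3.5\}$ for every $p\in\Pi\setminus\{0\}$, and that $c_2=\id$ on $N(0,3.5)$.

The map $c_2^{-1}c_1$ is defined off the closed cubes of radius $2.1$ about the points of $\Pi$, and
it is the identity around each of them except the one at $0$. Extending it over those cubes by the
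identity, we obtain a small map $J\in\Gamma$ with domain $\{|w|>2.1\}$. It equals $\psi g^{-1}$ for
$|w|<3.4$, is the identity outside $\{t\geq-20,\ |z|\leq20\}$, and commutes with $\tau$ for $t\geq100$.

On $\{|w|>2.1\}$, let $\tilde J$ be $\kappa J\kappa^{-1}$ inside $\kappa(Z)$ and the identity outside it.
Finally, let
\[G(w)=\begin{cases}
\tilde J(g(w)) & \text{if } 2.5<|w|<R\\
\psi(w) & \text{if } |w|<3.
\end{cases}\]

\textit{Verification.}
The map $\tilde J$ is injective, and it is small because $\kappa$ is Lipschitz on $Z$. Away from $q$ it
is locally in $\Gamma$. For large $t$ we have $b'(t)=1/(t\log^2t)$, and on $Z$
\begin{equation}\label{eq-conformal}
D\kappa(t,z)=b'(t)\big(I+O(1/t)\big).
\end{equation}
So $\tilde J$ and $\tilde J^{-1}$ move the point $\kappa(t,z)$ by $O(1/t)$, while the distance from
this point to $q$ is at least $1/\log t$. Therefore
\begin{equation}\label{eq-tip}
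|\tilde J^{\pm1}(w)-w|=O\big(e^{-1/|w-q|}\big)\qquad\text{as }w\to q.
\end{equation}
In particular both maps are differentiable at $q$. If $g\in\cL$, then by periodicity $J^{\pm1}$ have a
uniform local Lipschitz constant for large $t$. By \eqref{eq-conformal}, and since $b'(t+s)/b'(t)\to1$
uniformly for $|s|\leq1$, the same holds for $\tilde J^{\pm1}$ in a punctured neighborhood of $q$.
Being continuous, they are Lipschitz near $q$. So $\tilde J\in\Gamma$.

The two clauses defining $G$ agree on their overlap, since $\kappa$ is the identity for $t\leq20$.
Both are small embeddings, so $G$ is a small member of $\Gamma$. By the choice of $R$, it equals $g$
for $|w|>R-1$.
\end{proof}

Following Kirby~\cite{Kirby}, we will lift small embeddings along immersions. These are supplied by
the local $h$-principle, in its relative and $C^0$-dense form.

\begin{thm}{\rm (Hirsch, Gromov; see \cite[Section 7.2]{EM})}\label{thm-imm}
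Let $W$ be a smooth $n$-manifold, let $\Sigma\subseteq W$ be a compact polyhedron of dimension less
than $n$, and let $\Sigma_0$ be a possibly empty subpolyhedron. Let $\beta:W\to\R^n$ be smooth, and
let $B:TW\to\R^n$ be a continuous fiberwise linear isomorphism that equals $D\beta$ near $\Sigma_0$.
Then there is a smooth immersion $\alpha$ of a neighborhood of $\Sigma$ into $\R^n$, as $C^0$-close to
$\beta$ as we like, such that $\alpha=\beta$ near $\Sigma_0$ and $D\alpha$ is homotopic to $B$ through
fiberwise isomorphisms.
\end{thm}

The next lemma is the heart of the construction. We pass from the given map to a periodic one, and
then halve the period again and again. All layers are similar copies of just two maps, which preserves
the Lipschitz condition. We wait longer and longer between halvings, which gives a derivative in the
limit. The stacking of double covers is reminiscent of a construction of Siebenmann~\cite{Siebenmann}.

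\begin{lem}\label{lem-oneside}
Write points as $(x,z,t)\in\R^k\times\R^l\times\R$, where $k+l+1=n$. For every $\eps>0$ there is
$\delta>0$ as follows. Let $f\in\Gamma$ have domain $U=\{|z|<3,\ |t|<3\}$, be the identity for
$|x|\geq1$, and have $\Delta(f)\leq\delta$. Then there is $F\in\Gamma$ with domain $\{|z|<1,\ t>-3\}$
and $\Delta(F)\leq\eps$ that equals $f$ for $t\leq-1$, and is the identity if $t\geq4$ or $|x|\geq2$.
\end{lem}
\begin{proof}
We identify maps on $W=\R^k\times(\R^l/\Z^l)\times\R$ with maps on $\R^n$ that are $\Z^l$-periodic
in $z$. For $\lambda\in\{1,2\}$, let $S_\lambda(x,z,t)=\lambda\cdot(x,z,t-1)$.

\textit{Construction.}
We first choose four immersions into $U$. By Theorem~\ref{thm-imm} there is an immersion $\iota$ of a
neighborhood of $\{|x|\leq5,\ t=0\}$ in $W$ that is within $\frac14$ of the map
$(x,z,t)\mapsto(x,0,0)$, and whose derivative is homotopic to the constant $I$ as a map into $GL_n(\R)$.

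Let $Q=[-2,2]^k\times[0,1]^l\times[0,1]$, let $\Sigma$ be the image of $\partial Q$ in $W$, and let
$\Sigma_0$ be the part of $\Sigma$ where $t\in\{0,1\}$. Let $\lambda\in\{1,2\}$. By convex
interpolation we find a smooth map $\beta$ near the image of $Q$ that equals $\iota$ near $t=0$, equals
$\iota S_\lambda$ near $t=1$, and is within $\frac14$ of $(\mu(t)x,0,0)$ for a function $\mu\geq1$.
Both $D\iota$ and $D(\iota S_\lambda)=\lambda\,D\iota\circ S_\lambda$ are homotopic to the constant $I$,
so they have a common extension $B$ with values in $GL_n(\R)$. Theorem~\ref{thm-imm} now gives an
immersion $\alpha_\lambda$ of a neighborhood of $\Sigma$, within $\frac14$ of $\beta$, such that
\[\alpha_\lambda=\iota\ \text{ near }t=0,\qquad \alpha_\lambda=\iota S_\lambda\ \text{ near }t=1.\]
Let $Q_0=[-2,2]^{n-1}\times[-1,0]$. In the same way we obtain an immersion $\alpha_0$ of a neighborhood
of $\partial Q_0$ in $\R^n$ into $U$ that is the identity near $t=-1$, equals $\iota$ near $t=0$, and
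changes $x$ by at most $\frac12$. Each of the four immersions sends points with $|x|\geq\frac32$ to
points with $|x|\geq1$.

Let $\alpha$ be one of these immersions, regarded as a map on a subset of $\R^n$. By compactness there
is $\rho>0$ such that $\alpha$ is uniformly bi-Lipschitz on the cubes $N(w,\rho)$, for all $w$ in a
slightly smaller neighborhood of the polyhedron in question. For these $w$ we define
\[f^\alpha(w)=\big(\alpha|_{N(w,\rho)}\big)^{-1}\big(f(\alpha(w))\big).\]
This map is small and is locally a smooth conjugate of $f$, so $f^\alpha\in\Gamma$. It is the identity
for $|x|\geq\frac32$. If $\alpha$ is periodic, then $f^\alpha$ commutes with the integer translations
of $z$. Let $e$ be $f^\iota$, extended by the identity to a neighborhood of the hyperplane $t=0$.

Identify $Q$ affinely with a cube, and use Lemma~\ref{lem-fill} to extend $f^{\alpha_\lambda}$ from a
neighborhood of $\partial Q$ over $Q$. Repeat this filling periodically in $z$, and use the identity for
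$|x|\geq2$. We obtain small maps $E_1,E_2\in\Gamma$, defined on a neighborhood of the slab $0\leq t\leq1$,
such that
\begin{equation}\label{eq-match}
E_\lambda=e\ \text{ near }t=0,\qquad E_\lambda=S_\lambda^{-1}eS_\lambda\ \text{ near }t=1.
\end{equation}
Likewise, filling $f^{\alpha_0}$ over $Q_0$ gives a small map $E_0\in\Gamma$ on a neighborhood of
$\{|z|\leq2,\ -1\leq t\leq0\}$ that equals $f$ near $t=-1$, equals $e$ near $t=0$, and is the identity
for $|x|\geq2$.

Let $\nu_i=\lceil2^i/(i+1)^2\rceil$, $t_0=0$ and $t_{i+1}=t_i+2^{-i}\nu_i$. The $t_i$ increase to a limit
$t_\infty<4$. Divide the slab $t_i\leq t\leq t_{i+1}$ into $\nu_i$ \emph{layers of level $i$}, each of
thickness $2^{-i}$. To such a layer, with lower face $t=s$, we assign the similarity
$\Theta(x,z,t)=2^i\cdot(x,z,t-s)$. We also assign to it the number $\lambda=2$ if it is the last layer of
its level, and $\lambda=1$ otherwise. For $|z|<1$, let
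\[F=\begin{cases}
f & \text{if } -3<t\leq-1\\
E_0 & \text{if } -1\leq t\leq0\\
\Theta^{-1}E_\lambda\Theta & \text{on each layer}\\
\id & \text{if } t\geq t_\infty.
\end{cases}\]

\textit{Verification.}
If a layer is assigned $\Theta$ and $\lambda$, then the next layer is assigned the similarity
$S_\lambda\Theta$. So by \eqref{eq-match} consecutive pieces agree near their common face.
More precisely, there is $r\in(0,\frac12)$, independent of $f$, such that the formula for a layer of
level $i$ is valid on the $2^{-i}r$-neighborhood of that layer. Hence $F$ is locally in $\Gamma$ off the
hyperplane $H=\{t=t_\infty\}$. Clearly $F$ is small and has the required values.

For small $\delta$, all points of a layer of level $i$, and all points beyond it, are moved by less
than $2^{-i}r/2$. If two such points have the same image and one of them is in the layer, then both
lie in its $2^{-i}r$-neighborhood, so they are equal. The same argument applies to the first two
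pieces. Thus $F$ is injective.

It remains to examine $F$ at $H$. A point $w$ in a layer of level $i$ is moved by at most $2^{-i}$
under $F$ and under $F^{-1}$, whereas
\[\dist(w,H)\geq\sum_{j>i}\frac1{(j+1)^2}\geq\frac1{i+2}.\]
Therefore, near $H$,
\begin{equation}\label{eq-plane}
|F^{\pm1}(w)-w|\leq4\cdot2^{-1/\dist(w,H)}.
\end{equation}
So $F$ and $F^{-1}$ are differentiable at the points of $H$, with derivative $I$.
If $f\in\cL$, then $E_1^{\pm1}$ and $E_2^{\pm1}$ have a uniform local Lipschitz constant near the slab,
since they are periodic in $z$ and are the identity for $|x|\geq2$. Conjugation by a similarity
preserves this constant. So $F^{\pm1}$ are Lipschitz near $H$, and in all cases $F\in\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-flexible}]
Only (F2) needs proof. Let $f$ be as in (F2). If $k=n$ we take $F=f$. Otherwise let $t$ be one of the
$y$-coordinates and let $z$ be the others. Restrict $f$, make a coordinatewise change, and apply
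Lemma~\ref{lem-oneside}, once for $t$ and once for $-t$. We can arrange that both resulting maps equal
$f$ for $|t|\leq1$, and are the identity for $t\geq\frac32$ and for $t\leq-\frac32$ respectively.
Use the first for $t\geq0$ and the second for $t\leq0$. This gives a small member of $\Gamma$ that is
defined for all $t$. In the process the range of $z$ shrinks, and the box in the $x$-coordinates outside
which the map is the identity grows. By the choice of the coordinatewise change, both changes can be
made as slight as we like.

Now count $t$ among the $x$-coordinates and repeat. After $n-k$ steps we have a small embedding
$F\in\Gamma$ of $\R^n$ that equals $f$ on $\{|y|\leq1\}$ and is the identity outside
$\{|x|\leq a,\ |y|\leq2\}$. It is onto because its displacement is finite.
\end{proof}

The restriction $n\neq4$ enters only through the following classical result.

\begin{thm}\label{thm-classical}
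If $n\neq4$, then every embedding of an open cube into $\R^n$ is a uniform limit of smooth
embeddings with nowhere vanishing Jacobian.
\end{thm}
\begin{proof}
For $n\leq3$ this is due to Moise and Munkres, see~\cite{Munkres}. For $n\geq5$ it goes back to Connell,
Bing and Kirby, and it follows from Kirby and Siebenmann~\cite{KS}. Namely, the smooth structure pulled
back by the embedding is concordant to the standard one, since the cube is contractible
\cite[Essay IV, Theorem 10.1]{KS}. So the two structures are related by a diffeomorphism arbitrarily close
to the identity \cite[Essay I, Theorem 4.1]{KS}.
\end{proof}

\begin{thm}\label{thm-notfour}
Let $n\neq4$. Every topological $n$-manifold has a $\cD$-atlas, and every homeomorphism between
$\cD$-manifolds of dimension $n$ can be approximated by $\cD$-homeomorphisms.
\end{thm}
\begin{proof}
By Theorem~\ref{thm-classical}, every embedding in $\R^n$ belongs to $\overline{\cD}$. Since $\cD$ is
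flexible, Propositions~\ref{prop-atlas} and~\ref{prop-approx} apply.
\end{proof}

\section{Derivatives of higher order}\label{sec-higher}

In~\cite{KT}, passing to multiply differentiable functions makes no difference. For manifolds it does:
a twice differentiable atlas is $C^1$, so by Whitney's theorem it exists only on smoothable manifolds.
However, the difference disappears again if higher derivatives are understood in the sense of Peano.

We say that $f$ \emph{has Taylor expansions of all orders} at $p$ if for every $m$ there is a polynomial
map $q$ with $f(w)-q(w)=o(|w-p|^m)$ as $w\to p$. Let $\cT$ consist of those $f\in\cL$ such that $f$ and
$f^{-1}$ have Taylor expansions of all orders at every point, and are smooth outside relatively closed
null sets. Taylor expansions can be composed, and bi-Lipschitz maps preserve null sets.
So $\cT$ is a pseudogroup, and $\cT\subseteq\cD\cap\cL$.

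\begin{prop}\label{prop-taylor}
The pseudogroup $\cT$ is flexible.
\end{prop}
\begin{proof}
Apart from pseudogroup operations with smooth maps, section~\ref{sec-cons} uses only two steps:
the extension of $\tilde J$ over the point $q$, and the extension of $F$ over the hyperplane $H$.
We saw that both preserve $\cL$. By \eqref{eq-tip} and \eqref{eq-plane}, at the added points these maps
and their inverses agree with the identity to infinite order. The added points form a closed null set.
\end{proof}

The next proposition shows that every differentiable manifold has a compatible $\cT$-atlas.

\begin{prop}\label{prop-sub}
Let $\Gamma\subseteq\cD$ be flexible. Then every maximal differentiable atlas contains a $\Gamma$-atlas.
Any two such $\Gamma$-atlases are related by a $\Gamma$-homeomorphism, which can be chosen within any
given tolerance of the identity.
\end{prop}
\begin{proof}
Let $\mathcal A$ be a maximal differentiable atlas on $M$. By Corollary~\ref{cor-baire} there is a
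$\Gamma$-atlas $\mathcal B$ that is $\bG$-compatible with $\mathcal A$. As $\Gamma\subseteq\cD$, the
identity $(M,\mathcal A)\to(M,\mathcal B)$ is a $\overline{\cD}$-homeomorphism between $\cD$-manifolds.
By Proposition~\ref{prop-approx} there is a $\cD$-homeomorphism $g$ between them. The charts $\psi g$
with $\psi\in\mathcal B$ form a $\Gamma$-atlas contained in $\mathcal A$. For the second statement,
apply Corollary~\ref{cor-baire} to the identity.
\end{proof}

\section{Polynomial time computable atlases}\label{sec-poly}

We use polynomial time computability of real functions in the sense of Ko~\cite{Ko}: given access to
approximations of the argument, the value can be found to within $2^{-m}$ in time polynomial in $m$.
A map on an open set is \emph{locally polynomial time computable} if this holds on some closed rational
box around each point, and hence on every closed rational box in the domain. Let $\cP$ consist of those
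$f\in\cT$ for which $f$ and $f^{-1}$ are locally polynomial time computable. This is a pseudogroup.

\begin{thm}\label{thm-poly}
The pseudogroup $\cP$ is flexible.
\end{thm}
\begin{proof}
First, a smooth, locally polynomial time computable embedding $f$ with nowhere vanishing Jacobian belongs
to $\cP$. Indeed, $f^{-1}(v)$ is locally the fixed point of the contraction $w\mapsto w-A(f(w)-v)$, for a
suitable rational matrix $A$, and $O(m)$ iterations give it to within $2^{-m}$. This proves (F1).

For (F2) we go through section~\ref{sec-cons} again. The coordinatewise changes and the maps $\kappa$,
$\phi$ and $\sigma$ can be built from rational numbers, $\exp$, $\log$ and the usual smooth step functions,
so we may take them in $\cP$. Before choosing the other immersions, replace $\iota$ by a $C^1$-close map
given by rational polynomials in $x$, $t$, $\cos2\pi z_j$ and $\sin2\pi z_j$. Then replace each of the
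other immersions $\alpha$ by $\chi\alpha+(1-\chi)\tilde\alpha$. Here $\tilde\alpha$ is a $C^1$-close map
of the same form (an ordinary rational polynomial map in the case of $\alpha_0$). The function $\chi(t)$
is smooth and polynomial time computable, equals $1$ near the two extreme faces, and is supported where
$\alpha$ has its prescribed values. The new maps are immersions with the properties we used, and they are
locally in $\cP$.

So if the given map is in $\cP$, all pseudogroup operations keep us in $\cP$. By the proof of
Proposition~\ref{prop-taylor}, it remains to compute $\tilde J^{\pm1}$ near $q$ and $F^{\pm1}$ near $H$.
Let $m$ be large.

For $\tilde J^{\pm1}(w)$, let $30-u$ be the first coordinate of $w$. From an approximation of $u$ we can
confirm one of the inequalities $u\leq1/m$ and $u\geq1/(2m)$. In the first case $w$ is moved by $O(e^{-m})$,
and we output an approximation of $w$. In the second case the first coordinate of $\kappa^{-1}(w)$ is
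$e^{1/u}\leq e^{2m}$. In this range $\kappa$, $\kappa^{-1}$ and their derivatives are bounded by $2^{O(m)}$,
so $O(m)$ bits of working precision suffice to evaluate $\kappa J^{\pm1}\kappa^{-1}$. To evaluate
$J^{\pm1}$ we use that it is the identity for $|z|\geq20$ and commutes with $\tau$ for $t\geq100$.
This reduces the problem to a fixed compact box.

For $F^{\pm1}(w)$, compute the dyadic rationals $t_0,\dots,t_{m+3}$, and let $t$ be the last coordinate
of $w$. We can confirm one of the inequalities $t\geq t_{m+2}$ and $t\leq t_{m+3}$. In the first case we
output an approximation of $w$. In the second case, arithmetic with $O(m)$ bits finds a layer whose formula
is valid around $w$; no exact comparison is needed, because the formulas for adjacent layers overlap.
The corresponding $\Theta$ has ratio $2^{O(m)}$, and the evaluation of $E_\lambda^{\pm1}$ again reduces
to a fixed compact box by periodicity.
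\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-regular}]
By Theorem~\ref{thm-poly}, Proposition~\ref{prop-sub} applies to $\Gamma=\cP$.
\end{proof}

We claim no uniformity of the algorithms across charts. For a compact manifold, however, we may pass to
finitely many slightly smaller charts, and then finitely many algorithms describe all transition maps.

Finally we return to genericity. Extending the definition in~\cite{KT}, call a point of $\R^n$
\emph{$1$-generic} if it is an interior point of every $\Pi^0_1$ class that contains it.

\begin{cor}
Every topological manifold of dimension $n\neq4$ has an atlas whose transition maps are locally polynomial
time computable and everywhere differentiable, with derivatives that are locally bounded and continuous at
every $1$-generic point.
\end{cor}
\begin{proof}
By Theorems~\ref{thm-notfour} and~\ref{thm-regular} there is a $\cP$-atlas. For the continuity we argue as
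in \cite[Sections 3 and 4]{KT}. On a closed rational box, a partial derivative of a transition map is the
pointwise limit of a uniformly computable sequence of difference quotients. So the preimage of a rational
open interval is a union of $\Pi^0_1$ classes, and it is a neighborhood of each of its $1$-generic points.
\end{proof}

For a manifold that is not smoothable, such as Kervaire's, the derivatives in any such atlas must be
discontinuous at some of the remaining points.

\end{document}
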